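# Quasi-polynomial mixing of the $2d$ Villain and XY models at all temperatures and local sampling of the Coulomb gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Glauber dynamics of the $2d$ Villain and XY models in a box of side $L$ mixes in time at most
$$\exp\big(C(\log L)^4\big).$$
The bound holds at every temperature, including the critical point and the whole Berezinskii–Kosterlitz–Thouless phase. It is uniform in the boundary condition and also holds on the torus. To our knowledge, the best previous bound in this phase was $e^{CL}$. As a consequence, the local algorithm of Garban and Sepúlveda samples the $2d$ lattice Coulomb gas in quasi-polynomial time at every temperature.

The main step is a non-perturbative screening estimate. For arbitrary boundary spins, the free energy of a box is a function of the left half of the boundary plus a function of the right half, up to an error $O((\log L)^3)$.

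## 1. Introduction

The XY and Villain models on $\mathbb Z^2$ undergo a Berezinskii–Kosterlitz–Thouless (BKT) transition driven by their vortices. The transition was established by Fröhlich and Spencer [FS81], and Garban and Sepúlveda [GS20] bounded from below the fluctuations that the vortices produce. Much of the equilibrium picture has since been confirmed: see [BPR24, OAI26] for scaling limits and [PW26] for the two-point function of the Villain model.

Far less is known about the dynamics. In [GS20, Section 4], the long-range Coulomb gas is sampled by running a local Markov chain for the Villain model. That chain is expected there to equilibrate in polynomial time, with an exponent depending on the temperature, and the question is left open. Caputo, Ott and Shapira [COS24] single out polynomial relaxation of $O(N)$ models in dimension $d\ge2$ as a difficult open problem. In the BKT phase we know of no upper bound better than $e^{CL}$. This bound comes from cutting $L$ edges and holds for any bounded interaction [Mar99]. It is the true order for the low-temperature Ising model with free boundary conditions.

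The vortices are the source of the difficulty. They make the energy non-convex and the dynamics non-monotone. Moreover, any argument by blocks must deal with arbitrary boundary spins, which frustrate the system and destroy the usual correlation inequalities. In this paper we show that the vortices also help: they screen an arbitrary boundary condition, and what survives has polylogarithmic size.

### 1.1. Main results.

Fix $\beta>0$ and give each edge $e$ of $\mathbb Z^2$ a coupling $\beta_e\in[0,\beta]$. The edge weights are
$$w_e(t)=\sum_{m\in\mathbb Z}e^{-\frac{\beta_e}{2}(t+2\pi m)^2}\quad\text{(Villain)},\qquad w_e(t)=e^{\beta_e\cos t}\quad\text{(XY)},$$
with $w_e\equiv1$ if $\beta_e=0$. Throughout, $c$ and $C$ are positive constants that depend only on $\beta$. In particular $\max w_e\le C\min w_e$.

Let $R\subset\mathbb Z^2$ be a rectangle with sides at least $2$. Let $\partial R$ be the set of vertices on its sides and $R^\circ=R\setminus\partial R$. For a boundary condition $\tau:\partial R\to\mathbb R/2\pi\mathbb Z$, set
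$$\mu_R^\tau(d\theta)=\frac1{Z_R(\tau)}\prod_{e\cap R^\circ\ne\emptyset}w_e(\mathbf d\theta(e))\prod_{x\in R^\circ}d\theta_x,\qquad\theta|_{\partial R}=\tau,$$
where $\mathbf d\theta(e)$ is the increment of $\theta$ along $e$. Dirichlet boundary conditions correspond to $\tau\equiv0$. Free boundary conditions correspond to $\beta_e=0$ on the edges touching $\partial R$.

#### 1.1.1. Glauber dynamics.

In the Glauber dynamics, each unpinned spin is resampled at rate $1$ from its conditional law given the others. Write $\operatorname{Var}_x$ for the variance under this conditional law. The relaxation time $t_{\rm rel}$ is the best constant in
$$\operatorname{Var}(F)\le t_{\rm rel}\sum_x\mathbb E[\operatorname{Var}_x(F)].$$
The mixing time $t_{\rm mix}$ is the first time at which the total variation distance to equilibrium is at most $1/4$ for every initial configuration.

**Theorem 1.1.** *For every $\beta>0$ there is $C=C(\beta)$ such that the following holds for all $L\ge2$ and all couplings in $[0,\beta]$. Consider the Villain or XY model either on a rectangle with sides at most $L$ and an arbitrary boundary condition, or on the torus $(\mathbb Z/L\mathbb Z)^2$. Then*
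$$t_{\rm rel},\ t_{\rm mix}\ \le\ \exp\big(C(\log L)^4\big).$$
*The same bound holds for the inverse spectral gap of the Langevin dynamics.*

*Remark 1.* We do not obtain the conjectured polynomial bound, which remains open. Nothing better than a polynomial can hold in general: at low temperature, the test function $\sum_x\cos\theta_x$ and the power-law lower bound of [FS81] show that $t_{\rm rel}$ grows at least like a power of $L$.

*Remark 2.* Relaxation of the XY model was previously understood at high temperature (see e.g. [BB19]), in mean field [BM20] and in dimension one [CS21, COS24]. For $\beta<\beta_c$, D'Alimonte and Lammers [DL26] use an auxiliary monotone dynamics to show that the model is a factor of i.i.d. with exponential tails. Miao [Mia26, Appendix A] samples the XY model in polynomial time by a reduction to the permanent, which gives no information on local dynamics.

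For discrete planar spins, polynomial mixing of the critical Ising model is due to Lubetzky and Sly [LS12]. Quasi-polynomial bounds were proved for the critical $4$-state Potts model [GL18] and for the Ising plus phase [LMST13]. The latter was recently improved to a polynomial bound [GG26].

*Remark 3.* One should not expect Theorem 1.1 to follow from rotation invariance alone. Some planar rotation-invariant models break a discrete symmetry [Shl80], and should therefore mix exponentially slowly. Our proof uses ferromagnetism as well.

#### 1.1.2. Sampling the $2d$ Coulomb gas.

Consider $\Lambda_n=[-n,n]^2\cap\mathbb Z^2$ with free or zero boundary conditions, as in [GS20]. The Coulomb gas is the integer-valued function $q$ on the faces, other than a root face, with law
$$\mathbb P^{Coul}_\beta(q)\propto\exp\Big(-\tfrac{(2\pi)^2\beta}{2}\langle q,(-\Delta)^{-1}q\rangle\Big).$$
Given a Villain configuration $\theta$, draw independent integers $m(e)$ with weights $\exp(-\frac\beta2(\mathbf d\theta(e)+2\pi m(e))^2)$. By [GS20, Theorem 3.1], the curl $q=\mathbf dm$ has law $\mathbb P^{Coul}_\beta$.

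**Corollary 1.2.** *Let $\beta>0$, $n\ge2$ and $\varepsilon\le1/2$.*

1. *Run the Villain Glauber dynamics from any configuration for time $\exp(C(\log n)^4)\log(1/\varepsilon)$, then draw $m$. The law of $\mathbf dm$ is within $\varepsilon$ of $\mathbb P^{Coul}_\beta$ in total variation.*
2. *Consider the chain on $q$ in which each vertex of $\Lambda_n$, at rate $1$, resamples the charges of the faces around it given all other charges. Its relaxation time is at most $\exp(C(\log n)^4)$.*

#### 1.1.3. Screening of arbitrary boundary conditions.

Both results follow from a static estimate.

**Theorem 1.3.** *Let $R=[-a,a']\times[0,h]$ with $h\ge2$ and $a,a'\ge h/5$. Write a boundary condition as $(u,v)$, where $u$ is its restriction to $\{x_1\le0\}$ and $v$ its restriction to $\{x_1\ge1\}$. For the Villain and XY models, and for all $u,u',v,v'$,*
$$\frac{Z_R(u,v)\,Z_R(u',v')}{Z_R(u,v')\,Z_R(u',v)}\le\exp\big(C(\log h)^3\big).$$

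*N.B.* For the Gaussian free field, with boundary values whose increments are bounded, the logarithm of this ratio can be of order $h^2$. The theorem is therefore a statement about vortices and not about spin-waves.

### 1.2. Idea of the proof.

The signs of $\sin\theta$ and $\cos\theta$ form two Ising models, each with its own random-cluster representation [Wol89]. If we reveal the clusters outside a domain but not their signs, we get a *ferromagnetic* boundary condition. Such boundary conditions are ordered, as observed by Chayes [Cha98], and the two extremal ones differ by a rotation of angle $\pi/2$. A spin-wave therefore controls them all.

An arbitrary boundary condition is a ferromagnetic one in which the signs of some clusters are also prescribed. We control this conditioning by comparing two estimates in a box of size $r$.

- Under a ferromagnetic boundary condition, having $k$ macroscopic clusters has probability at most $Ce^{-ck^2}$.
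- Any prescription of signs on $k$ clusters has probability at least $e^{-Ck\log r}$. This is the cost of $O(k)$ vortices.

If $k$ clusters carry signs from the boundary into the box, then only about $\sqrt{k\log r}$ macroscopic clusters survive further inside. Taking the worst case on both sides gives $k\le C\log r$, whatever the boundary condition.

To prove Theorem 1.3, we separate the two halves of $R$ by a lens which touches $\partial R$ only at its two tips. There are $O(\log h)$ scales near each tip, so $O((\log h)^2)$ clusters carry a sign to the lens. Ignoring their signs costs $\exp(C(\log h)^3)$. The fourth logarithm in Theorem 1.1 is the number of steps in a standard bisection.

### 1.3. Organization of the paper.

Section 2 introduces the representation and its monotonicity. Sections 3 and 4 prove the two estimates above. Section 5 combines them and proves Theorem 1.3. Theorem 1.1 and Corollary 1.2 are proved in Section 6.

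## 2. Preliminaries

Distances are in the sup norm. We write $\Lambda_r(z)=z+[-r,r]^2\cap\mathbb Z^2$ and $\Lambda_r=\Lambda_r(0)$.

### 2.1. From XY to Villain.

Fix $M\ge1$. Replace each edge $e$ by a path of $M$ edges with coupling $J=M\beta_e$, and consider the XY model on this graph. For $M=1$ this is the original XY model. In general, integrating out the new spins gives an edge weight proportional to
$$\sum_{k\in\mathbb Z}\Big(\frac{I_k(M\beta_e)}{I_0(M\beta_e)}\Big)^Me^{ikt},$$
where $I_k$ is the modified Bessel function. For $\beta_e>0$, the $k$-th coefficient tends to $e^{-k^2/(2\beta_e)}$ as $M\to\infty$. It is at most the $|k|$-th power of the first coefficient, because $k\mapsto I_k$ is log-concave. The weight therefore converges uniformly to a multiple of the Villain weight. This limit is classical, see [NW19, AHPS21].

It thus suffices to prove Theorem 1.3 for the subdivided XY model, with constants independent of $M$. We work with this model until the end of Section 5.

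A model on a lattice subgraph always lives on its subdivision, while sets such as $\partial R$ or $\Lambda_r$ consist of lattice vertices. For a graph $H$ with couplings $J$, let
$$\mathcal E_H(f)=\sum_{e\in E(H)}J_e\,(\mathbf df(e))^2 .$$
Functions on lattice vertices are extended linearly along the edges. Hence, for every $M$,
$$\mathcal E_H(f)\le\beta\sum_{e\text{ lattice edge of }H}(\mathbf df(e))^2.\tag{2.1}$$

### 2.2. The random-cluster representation.

Let $H=(V,E)$ be a finite graph with couplings $J_e\ge0$. Write
$$\sin\theta_x=\sigma^1_x\sin\alpha_x,\qquad\cos\theta_x=\sigma^2_x\cos\alpha_x,\qquad\alpha_x\in[0,\pi/2],\quad\sigma^i_x\in\{\pm1\}.$$
For $e=xy$, put $K^1_e=J_e\sin\alpha_x\sin\alpha_y$ and $K^2_e=J_e\cos\alpha_x\cos\alpha_y$. Then $J_e\cos(\theta_x-\theta_y)=\sum_iK^i_e\sigma^i_x\sigma^i_y$.

Introduce $\omega^1,\omega^2\in\{0,1\}^E$ and give $(\alpha,\sigma,\omega)$ the weight
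$$\prod_{i=1,2}\ \prod_{e=xy}\Big(e^{-K^i_e}\mathbf 1_{\omega^i_e=0}+2\sinh(K^i_e)\,\mathbf 1_{\omega^i_e=1}\mathbf 1_{\sigma^i_x=\sigma^i_y}\Big).\tag{2.2}$$
Summing over $\omega$ gives back the XY weight. We call $i$ the colour. A *cluster* of colour $i$ is a connected component of the open edges of $\omega^i$; boundary wirings are not used in this definition. The map $\theta\mapsto\pi/2-\theta$ exchanges the two colours.

We extend $\mu^\tau_R$ by using (2.2) with $(\alpha,\sigma)$ fixed on $\partial R$. A sign that $\tau$ leaves undetermined is set to $+$, and the edges along $\partial R$ have coupling $0$.

### 2.3. Boundary conditions.

**Definition 2.1.** A *ferromagnetic boundary condition* on $B\subset V$ is a triple $\zeta=(\alpha_B,P^1,P^2)$, where $P^1$ and $P^2$ are partitions of $B$. Restrict (2.2) to configurations with the given $\alpha_B$ and with $\sigma^i$ constant on each block of $P^i$. We write $Z^\zeta_H$ for the total mass and $\phi^\zeta_H$ for the normalized measure.

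Given $\alpha$, the configurations $\omega^1$ and $\omega^2$ are independent FK-Ising models, wired according to $P^1$ and $P^2$. Given $(\alpha,\omega)$, the wired clusters carry independent uniform signs.

We use two Markov properties. Both follow by summing (2.2) over the signs outside the subgraph in question.

**(M1)** Let $H'$ be a subgraph of $H$. Let $B'\subset V(H')$ contain every vertex of $H'$ that lies in $B$ or is incident to an edge outside $H'$. Under $\phi_H^\zeta$, condition on $\omega$ outside $H'$ and on $\alpha$ outside $V(H')\setminus B'$. Then the law in $H'$ is $\phi_{H'}^{\zeta'}$ for a ferromagnetic boundary condition $\zeta'$ on $B'$.

**(M2)** Let $D\subset R$ be a union of closed unit squares bounded by a simple lattice cycle $\Gamma$. An edge of $R$ is *exterior* if it is not contained in $D$. The *exterior data* $X$ consist of $\omega$ on the exterior edges, and of $\alpha$ on $\Gamma$ and outside $D$.

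The clusters formed by exterior edges induce two partitions of $\Gamma$, which are non-crossing by planarity. So $X$ defines a ferromagnetic boundary condition $\zeta(X)$ on $\Gamma$. A block is *marked* if its exterior cluster meets $\partial R$, in which case $\tau$ dictates its sign. Let $k(X)$ be the number of marked blocks of both colours, and let $\mathcal S$ be the event that each of them has its dictated sign. Under $\mu_R^\tau$, given $X$, the law in $D$ is
$$\phi_D^{\zeta(X)}(\,\cdot\mid\mathcal S).$$

### 2.4. Monotonicity and spin-waves.

Write $\zeta\le\zeta'$ if $\alpha_B\le\alpha'_B$, the partition $P^1$ is finer than $P'^1$, and $P^2$ is coarser than $P'^2$. The maximal element $\top$ has $\alpha_B=\pi/2$, a single block for colour $1$ and singletons for colour $2$. The minimal element $\bot$ is obtained from it by exchanging the colours, so that $\alpha_B=0$.

For $\lambda\in\{0,1\}^{B\times B}$, let $\mathcal Z^i_H(\alpha;\lambda)$ be the Ising partition function with couplings $K^i$ and the constraints $\sigma^i_x=\sigma^i_y$ whenever $\lambda_{xy}=1$. Identifying a partition with the indicator of its equivalence relation, we have
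$$Z_H^\zeta=\int\mathcal Z^1_H(\alpha;P^1)\,\mathcal Z^2_H(\alpha;P^2)\,d\alpha_{V\setminus B}.$$

Recall that $G$ is *supermodular* if $G(s\vee t)+G(s\wedge t)\ge G(s)+G(t)$. Positive log-supermodular functions remain so when variables are integrated out, and log-supermodular probability densities satisfy the FKG inequality [KR80]. The next lemma is essentially in [Cha98]; see also [DF22, DL26].

**Lemma 2.2.** *The function $\log\mathcal Z^1_H$ is supermodular in $(\alpha,\lambda)$, and $\log\mathcal Z^2_H$ is supermodular in $(\alpha,-\lambda)$.*

*Proof.* By the Griffiths inequalities, the logarithm of a ferromagnetic Ising partition function has nonnegative first and second derivatives in the couplings. Take couplings $J_{xy}r_xr_y+T\lambda_{xy}$ with $r,\lambda\ge0$. By the chain rule, all mixed second derivatives in $(r,\lambda)$ are nonnegative, which gives supermodularity.

Subtract the linear term $T\sum\lambda_{xy}$ and let $T\to\infty$ to obtain the constraints. Finally set $r=\sin\alpha$ for colour $1$ and $r=\cos\alpha$ for colour $2$. In the second case we use that reversing the order of all variables preserves supermodularity. ∎

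In the rest of this section, $B=B_0\sqcup B_1$ and $f:V\to\mathbb R$ equals $0$ on $B_0$ and $1$ on $B_1$. Let $z_t$ be the XY partition function on $H$ with $\theta=0$ on $B_0$ and $\theta=t$ on $B_1$.

**Lemma 2.3.** *We have $z_t\ge e^{-t^2\mathcal E_H(f)/2}z_0$. Moreover,*
$$\phi_H^\top\big(\text{no cluster of colour }1\text{ meets both }B_0\text{ and }B_1\big)=z_\pi/z_0 .$$

*Proof.* Change variables $\theta\to\theta+tf$ and apply Jensen's inequality under the measure with zero boundary values. Under this measure $\mathbb E[\sin\mathbf d\theta(e)]=0$, so
$$\log\frac{z_t}{z_0}\ge\sum_eJ_e\,\mathbb E[\cos\mathbf d\theta(e)]\big(\cos(t\,\mathbf df(e))-1\big)\ge-\frac{t^2}2\mathcal E_H(f).$$

For the identity, we may fix $\sigma^1=+$ on $B$. On the event in question, flip $\sigma^1$ on the clusters that meet $B_1$. This is a weight-preserving bijection onto the configurations with $\theta=\pi/2$ on $B_0$ and $\theta=-\pi/2$ on $B_1$. Rotation invariance concludes. ∎

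**Proposition 2.4.** *Let $\zeta_0$ and $\zeta_1$ be ferromagnetic boundary conditions on $B_0$ and $B_1$, with no wiring between the two sets. Then*
$$1\le\frac{Z_H^{\zeta_0,\zeta_1}\,Z_H^{\bot,\bot}}{Z_H^{\zeta_0,\bot}\,Z_H^{\bot,\zeta_1}}\le e^{\pi^2\mathcal E_H(f)/4}.$$

*Proof.* Apply Lemma 2.2 and integrate over $\alpha_{V\setminus B}$. This shows that the ratio is increasing in $\zeta_0$ and in $\zeta_1$. It equals $1$ when $\zeta_0=\bot$.

Summing over the signs on $B$ gives
$$Z^{\top,\top}_H=Z^{\bot,\bot}_H=2^{|B|+1}(z_0+z_\pi),\qquad Z^{\top,\bot}_H=Z^{\bot,\top}_H=2^{|B|+2}z_{\pi/2}.$$
By Lemma 2.3 we have $z_\pi\le z_0$. The maximal ratio is therefore at most $(z_0/z_{\pi/2})^2\le e^{\pi^2\mathcal E_H(f)/4}$. ∎

## 3. Crossing clusters under ferromagnetic boundary conditions

### 3.1. Geometric tails.

We keep the notation $H,B_0,B_1,f$. Let $N^i$ be the number of clusters of colour $i$ that meet both $B_0$ and $B_1$.

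**Lemma 3.1.** *For every ferromagnetic boundary condition $\zeta$ on $B$ and every $j\ge1$,*
$$\phi_H^\zeta(N^i\ge j)\le\big(1-e^{-\pi^2\mathcal E_H(f)/2}\big)^j .$$

*Proof.* By symmetry take $i=1$. Reveal the colour-$1$ clusters of the vertices of $B_0$ one at a time, and stop when $j-1$ of them have met $B_1$. If $j=1$, reveal nothing. Suppose the procedure does stop in this way, which happens exactly when $N^1\ge j-1$.

Let $U$ be the union of the revealed clusters, and condition also on $\alpha_U$. Let $H'$ be the graph induced on $V\setminus U$, and put $B'=B\setminus U$. It suffices to bound the conditional probability of
$$\mathcal C=\{\omega^1\text{ connects }B_0\setminus U\text{ to }B_1\setminus U\text{ in }H'\}$$
by $1-e^{-\pi^2\mathcal E_H(f)/2}$.

Write $\hat\alpha$ for the angles outside $B\cup U$. Given $\hat\alpha$, the restriction of $\omega^1$ to $H'$ is an FK-Ising model with some wiring $P'$ of $B'$. This model is increasing in its couplings and in its wiring [Gri06]. So $\mathcal C$ has probability at most
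$$p(\hat\alpha):=\phi_{H'}^\top(\mathcal C\mid\hat\alpha),$$
and $p$ is increasing.

The edges between $U$ and $V\setminus U$ are closed in $\omega^1$. The conditional density of $\hat\alpha$ is therefore proportional to
$$\prod_{e\text{ between }U\text{ and }V\setminus U}e^{-K^1_e}\ \cdot\ \mathcal Z^1_{H'}(\hat\alpha,\alpha_{B'};P')\ \cdot\ \mathcal Z^2_H(\hat\alpha,\alpha_{B\cup U};P^2).$$
Its density under $\phi^\top_{H'}$ is proportional to
$$\mathcal Z^1_{H'}(\hat\alpha,\tfrac\pi2;\text{wired})\ \cdot\ \mathcal Z^2_H(\hat\alpha,\tfrac\pi2;P^2).$$
Indeed, setting $\alpha=\pi/2$ on $B\cup U$ makes all colour-$2$ couplings touching this set vanish.

Each factor $e^{-K_e^1}$ is decreasing in $\hat\alpha$. By Lemma 2.2, so are the ratio of the two $\mathcal Z^1$ factors and the ratio of the two $\mathcal Z^2$ factors. Thus the first density is a decreasing function times the second, and the second is log-supermodular. By the FKG inequality and Lemma 2.3, the conditional probability of $\mathcal C$ is at most
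$$\phi^\top_{H'}[p(\hat\alpha)]=\phi^\top_{H'}(\mathcal C)\le1-e^{-\pi^2\mathcal E_{H'}(f)/2}.$$
Since $\mathcal E_{H'}(f)\le\mathcal E_H(f)$, the lemma follows. ∎

### 3.2. Gaussian tails.

Restrict $\omega^1$ and $\omega^2$ to the box $\Lambda_{2r}(z)$. Let $N(z,r)$ be the number of resulting clusters, of both colours, that meet both $\Lambda_r(z)$ and $\partial\Lambda_{2r}(z)$. Each of them contains a vertex of $\partial\Lambda_r(z)$, so $N(z,r)\le16r$.

**Proposition 3.2.** *For all $r\ge1$ and every ferromagnetic boundary condition $\zeta$ on $\partial\Lambda_{2r}$,*
$$\phi^\zeta_{\Lambda_{2r}}\big[e^{cN(0,r)^2}\big]\le C.$$

*Proof.* Condition on $\alpha$ in $\Lambda_r$. Apply Lemma 3.1 with $B_0=\Lambda_r$, $B_1=\partial\Lambda_{2r}$ and $f(x)=(\|x\|/r-1)_+$. By (2.1), $\mathcal E(f)\le40\beta$. So there is $\kappa=\kappa(\beta)\in(0,1]$ such that, for all $r$ and $\zeta$,
$$\phi^\zeta_{\Lambda_{2r}}\big[e^{\kappa N(0,r)}\big]\le2.\tag{3.1}$$

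We improve the tail by passing to a smaller scale, in the spirit of [Aiz97]. Let $s\le r/20$ be a positive integer and put $\ell=r/s$. Let $Y$ be the set of $y\in s\mathbb Z^2$ with $\Lambda_{2s}(y)\subset\Lambda_{2r}$. Then $|Y|\le25\ell^2$.

A cluster counted by $N(0,r)$ contains a vertex of norm $r+3sj$ for each integer $0\le j\le\ell/3-1$. It therefore meets $\Lambda_s(y)$ for at least $\ell/4$ different $y\in Y$. For each such $y$ it leaves $\Lambda_{2s}(y)$, so it contains a cluster counted by $N(y,s)$. Distinct clusters contain distinct such subclusters. Hence
$$\sum_{y\in Y}N(y,s)\ge\tfrac\ell4\,N(0,r).$$

Split $Y$ into $25$ classes so that the boxes $\Lambda_{2s}(y)$ are disjoint within each class. By (M1), (3.1) and Hölder's inequality,
$$\phi^\zeta_{\Lambda_{2r}}\Big[\exp\Big(\frac\kappa{25}\sum_{y\in Y}N(y,s)\Big)\Big]\le2^{|Y|}.$$
It follows that
$$\phi^\zeta_{\Lambda_{2r}}\big(N(0,r)\ge t\big)\le\exp\big(25\ell^2-\kappa\ell t/100\big).$$

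Put $\delta=\kappa/10^4$. For $40/\delta\le t\le16r$, choose $s=\lceil r/(\delta t)\rceil$. Then $20\le\delta t/2\le\ell\le\delta t$, and the last bound is at most $e^{-ct^2}$. For $t>16r$ the probability is zero. ∎

## 4. The cost of prescribing signs

We call a domain $D$ as in (M2) *regular* if any two vertices $x,y\in\Gamma$ are joined by an arc of $\Gamma$ of length at most $C_0\|x-y\|$. Here $C_0$ is an absolute constant, chosen so that square boxes and the lenses of Section 5.2 are regular.

**Proposition 4.1.** *Let $D$ be regular, with diameter at most $\ell$, where $\ell\ge2$. Let $\zeta$ be a ferromagnetic boundary condition on $\Gamma$ with non-crossing partitions. Mark $k$ of the blocks and prescribe a sign for each of them. The event $\mathcal S$ that all marked blocks have their prescribed signs satisfies*
$$\phi_D^\zeta(\mathcal S)\ge e^{-Ck\log\ell}.$$

The prescribed signs force certain clusters of colour $1$ to stay apart, and likewise for colour $2$. These two requirements have opposite monotonicity, so FKG cannot combine them. We will instead realize them in disjoint regions, which are bands between level lines of one function.

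### 4.1. Two deterministic lemmas.

A *jump* of a function on $\Gamma$ is a lattice edge of the cycle along which the function changes value.

**Lemma 4.2.** *Let $P$ be a non-crossing partition of $\Gamma$ with $k$ marked blocks, each carrying a sign. There is $\chi:\Gamma\to\{\pm1\}$ which is constant on each block, has the prescribed value on each marked block, and has at most $2k$ jumps.*

*Proof.* Number the vertices of $\Gamma$ consecutively. The *span* of a block is the smallest interval containing it. Since $P$ is non-crossing, spans are nested or disjoint. Moreover, if a point of a block $A$ lies in the span of another block, then so does all of $A$.

Let $\chi(x)$ be the sign of the marked block with the shortest span containing $x$, and let $\chi(x)=+1$ if there is no such block. By the previous observation, $\chi$ is constant on blocks and has the prescribed values. It can jump only at the ends of the marked spans. ∎

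**Lemma 4.3.** *Let $D$ be as in Proposition 4.1 and let $A\subset\Gamma$ be such that $\mathbf 1_A$ has $j$ jumps. Then $\mathbf 1_A$ has an extension $f_A:D\to[0,1]$ with $\mathcal E_D(f_A)\le Cj\log\ell$.*

*Proof.* If $j=0$, take a constant. Otherwise put, on lattice vertices,
$$S(x)=d(x,A)+d(x,\Gamma\setminus A)\ge1,\qquad f_A(x)=\frac{d(x,\Gamma\setminus A)}{S(x)}.$$
Along a lattice edge at $x$, the function $f_A$ changes by at most $3/S(x)$.

The points of $A$ and of $\Gamma\setminus A$ closest to $x$ are joined by an arc of length at most $C_0S(x)$. This arc contains a jump. Writing $\mathcal J$ for the set of jumps, we get $1+d(x,\mathcal J)\le CS(x)$. By (2.1),
$$\mathcal E_D(f_A)\le C\sum_{x\in D\cap\mathbb Z^2}\big(1+d(x,\mathcal J)\big)^{-2}\le Cj\log\ell.\qquad∎$$

### 4.2. Proof of Proposition 4.1.

Let $\chi^1$ and $\chi^2$ be given by Lemma 4.2 for the two colours. Define $b:\Gamma\to\{0,1,2,3\}$ by
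$$b=0,\,1,\,2,\,3\qquad\text{when}\qquad(\chi^1,\chi^2)=(+,+),\ (-,+),\ (-,-),\ (+,-),$$
respectively. The function $b$ has at most $2k$ jumps. By Lemma 4.3, the function
$$g=f_{\{b\ge1\}}+f_{\{b\ge2\}}+f_{\{b\ge3\}}$$
extends $b$ and satisfies $\mathcal E_D(g)\le Ck\log\ell$.

**Step 1: removing steep edges.** Let $D'$ be the subdivided graph $D$ without the edges on which $|\mathbf dg|>1/10$. The couplings of the removed edges sum to at most $100\,\mathcal E_D(g)$. The event $\mathcal S$ depends only on $\sigma$, and each XY weight lies in $[e^{-J_e},e^{J_e}]$. Hence
$$\phi_D^\zeta(\mathcal S)\ge e^{-200\,\mathcal E_D(g)}\,\phi^\zeta_{D'}(\mathcal S).$$

**Step 2: three disjoint bands.** For $j=1,2,3$, let $T_j=(j-\frac34,\,j-\frac14)$. Let $H_j$ be formed by the edges of $D'$ that have an endpoint with $g\in T_j$. Since $|\mathbf dg|\le1/10$ on $D'$, the three graphs $H_j$ are disjoint.

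Let $\mathcal A_j$ be the event that no open path in $H_j$ joins $\{g\le j-\frac34\}$ to $\{g\ge j-\frac14\}$. Here we use colour $1$ for $j=1,3$ and colour $2$ for $j=2$.

A vertex with $g\in T_j$ does not belong to $\Gamma$, and all its edges in $D'$ belong to $H_j$. So (M1) applies to $H_j$ with boundary set $\{g\notin T_j\}$. Use Lemma 3.1, taking for $f$ the function $2(g-j+\frac34)$ truncated to $[0,1]$. It shows that, given $\omega$ outside $H_j$, the event $\mathcal A_j$ has probability at least $e^{-2\pi^2\mathcal E_{H_j}(g)}$. Therefore
$$\phi^\zeta_{D'}(\mathcal A_1\cap\mathcal A_2\cap\mathcal A_3)\ge e^{-2\pi^2\mathcal E_D(g)}.$$

**Step 3: choosing the signs.** Consider a path in $D'$ between two vertices of $\Gamma$. If $\chi^1$ differs at its endpoints, then $g$ crosses $T_1$ or $T_3$ along it. If $\chi^2$ differs at its endpoints, then $g$ crosses $T_2$.

So on $\mathcal A_1\cap\mathcal A_2\cap\mathcal A_3$, no open path of colour $i$ joins vertices with different $\chi^i$. The function $\chi^i$ is also constant on the blocks of $P^i$. Hence marked blocks of the same colour with opposite prescribed signs lie in different wired clusters. Given such a configuration $(\alpha,\omega)$, the event $\mathcal S$ has probability at least $2^{-k}$.

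Combining the three steps proves the proposition. ∎

## 5. Screening of arbitrary boundary conditions

### 5.1. Only logarithmically many clusters survive.

**Proposition 5.1.** *For every $r\ge1$ and every boundary condition $\tau$,*
$$\mu^\tau_{\Lambda_{4r}}[N(0,r)]\le C\log(r+1).$$

*Proof.* Let $\mathsf K$ be the supremum of $\mu^\tau_{\Lambda_{4s}}[N(0,s)]$ over all $s\le r$, all $\tau$ and all couplings in $[0,\beta]$. Then $\mathsf K\le16r<\infty$. For $s<10$ we have $N(0,s)\le160$. So fix $10\le s\le r$, and apply (M2) with $R=\Lambda_{4s}$ and $D=\Lambda_{2s}$.

We first bound the number $k(X)$ of marked blocks. Put $s'=\lfloor s/5\rfloor$ and cover $\partial\Lambda_{3s}$ by a bounded number of boxes $\Lambda_{s'}(z)$ with $z\in\partial\Lambda_{3s}$. Each box $\Lambda_{4s'}(z)$ lies strictly between $D$ and $\partial R$.

The exterior cluster of a marked block meets $\partial\Lambda_{3s}$, so it contains a cluster counted by one of the $N(z,s')$. Distinct exterior clusters contain distinct ones, so $k(X)\le\sum_zN(z,s')$. Conditioning on the spins on and outside $\partial\Lambda_{4s'}(z)$ shows that $\mu_R^\tau[N(z,s')]\le\mathsf K$. Hence
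$$\mu_R^\tau[k(X)]\le C\mathsf K.\tag{5.1}$$

Next, write $N=N(0,s)$. By Jensen's inequality, (M2), and Propositions 3.2 and 4.1,
$$\exp\big(c\,\mu^\tau_R[N^2\mid X]\big)\le\frac{\phi_D^{\zeta(X)}[e^{cN^2}]}{\phi_D^{\zeta(X)}(\mathcal S)}\le C\,e^{Ck(X)\log(r+1)}.$$
Take logarithms, average over $X$ and use (5.1). This gives
$$\mu_R^\tau[N]^2\le\mu_R^\tau[N^2]\le C+C\mathsf K\log(r+1).$$
Taking the supremum yields $\mathsf K^2\le C+C\mathsf K\log(r+1)$. Since $\mathsf K$ is finite, the proposition follows. ∎

### 5.2. The lens.

Let $R$ be as in Theorem 1.3, with $h\ge100$. The *lens* $D$ is the union of the squares
$$[i,i+1]\times[j,j+1],\qquad0\le j\le h-1,\qquad|i|\le\tfrac1{10}\min(j,h-1-j).$$
It is a discrete rhombus of fixed shape, so it is regular. It meets $\partial R$ only along one edge at the bottom and one edge at the top. It contains every edge of $R$ joining $\{x_1=0\}$ to $\{x_1=1\}$.

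**Lemma 5.2.** *For the lens and every $\tau$, we have $\mu_R^\tau[k(X)]\le C(\log h)^2$.*

*Proof.* Let $T=\{(0,0),(0,h)\}$. The lens is at distance at least $h/10$ from the vertical sides of $R$. So every $y\in D$ satisfies $d(y,T)\le5\,d(y,\partial R)+1$. By the triangle inequality,
$$d(z,T)\le6\big(d(z,D)+d(z,\partial R)\big)+1\qquad\text{for all }z\in R.\tag{5.2}$$

Let $\mathcal M$ be the set of lattice vertices $z\in R$ with $|d(z,D)-d(z,\partial R)|\le1$. Every path from $\Gamma$ to $\partial R$ meets $\mathcal M$. For $z\in\mathcal M$, let $\rho(z)$ be the smaller of the two distances. Then $\rho(z)\le h/2$, and (5.2) gives $d(z,T)\le12\rho(z)+7$.

The number of $z\in\mathcal M$ with $\rho(z)<16$ is therefore bounded, and each lies in one cluster of each colour.

Now let $4\le j\le\log_2h$. The vertices of $\mathcal M$ with $2^j\le\rho<2^{j+1}$ lie within distance $2^{j+5}$ of $T$. They can thus be covered by a bounded number of boxes $\Lambda_{2^{j-3}}(z)$ centred at such vertices. The larger boxes $\Lambda_{2^{j-1}}(z)$ avoid both $D$ and $\partial R$.

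As in the proof of (5.1), $k(X)$ is at most a constant plus the sum of the variables $N(z,2^{j-3})$ over all these boxes. By Proposition 5.1, each of them has mean at most $Cj$. Summing over $j$ proves the lemma. ∎

### 5.3. Proof of Theorem 1.3.

If $h<100$, a bounded number of weights $w_e$ couple the two halves of $R$, and the theorem is immediate. Let $h\ge100$, and consider the subdivided model and the lens $D$.

No exterior edge joins $\{x_1\le0\}$ to $\{x_1\ge1\}$. So the exterior data split as $X=(X_0,X_1)$ and the cycle splits as $\Gamma=\Gamma_0\sqcup\Gamma_1$, where the index $0$ stands for left and $1$ for right. The data $X_i$ define a ferromagnetic boundary condition $\zeta_i$ on $\Gamma_i$, with $k(X_i)$ marked blocks. Summing (2.2) over the signs outside $D$ gives
$$Z_R(u,v)=\iint Z_D^{\zeta_0,\zeta_1}\;\phi_D^{\zeta_0,\zeta_1}(\mathcal S)\;\nu_u(dX_0)\,\nu_v(dX_1).\tag{5.3}$$
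Here $\nu_u$ is a positive measure depending only on $u$. It collects the weights of the left exterior edges, and it vanishes when a left exterior cluster joins boundary vertices of opposite signs. The measure $\nu_v$ is defined in the same way on the right. After normalization, the integrand in (5.3) is the law of $X$ under $\mu_R^{(u,v)}$.

By Lemma 5.2 and Markov's inequality, there is $k_*=C(\log h)^2$ such that the product set
$$\mathcal G=\{k(X_0)\le k_*\}\times\{k(X_1)\le k_*\}$$
carries at least half of the integral (5.3), for every $(u,v)$. On $\mathcal G$, Proposition 4.1 gives
$$e^{-C(\log h)^3}\le\phi_D^{\zeta_0,\zeta_1}(\mathcal S)\le1.$$
The function $\mathbf 1_{\Gamma_1}$ has two jumps. So Lemma 4.3 and Proposition 2.4 give
$$1\le\frac{Z_D^{\zeta_0,\zeta_1}Z_D^{\bot,\bot}}{Z_D^{\zeta_0,\bot}Z_D^{\bot,\zeta_1}}\le h^C.$$

Define
$$\mathsf A(u)=\int_{k(X_0)\le k_*}Z_D^{\zeta_0,\bot}\,\nu_u(dX_0),\qquad\mathsf B(v)=\int_{k(X_1)\le k_*}\frac{Z_D^{\bot,\zeta_1}}{Z_D^{\bot,\bot}}\,\nu_v(dX_1).$$
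We have shown that, for all $u$ and $v$,
$$e^{-C(\log h)^3}\,\mathsf A(u)\mathsf B(v)\le Z_R(u,v)\le2h^C\,\mathsf A(u)\mathsf B(v).$$
The factors $\mathsf A$ and $\mathsf B$ cancel in the ratio of Theorem 1.3, and the constants do not depend on $M$. Taking $M=1$ proves the theorem for the XY model. Letting $M\to\infty$ proves it for the Villain model. ∎

## 6. Proof of the dynamical results

We return to the original lattice. The argument is the same for both models and follows the classical bisection scheme [Mar99]. Throughout this section, $K$ stands for a quantity of the form $\exp(C(\log L)^3)$.

### 6.1. Two blocks.

Say that a positive function $p(U,V)$ is *$K$-factorized* if
$$p(U,V')\,p(U',V)\le K\,p(U,V)\,p(U',V')\qquad\text{for all }U,U',V,V'.$$
This property is unaffected by factors depending only on $U$ or only on $V$. It implies that $p$ is within a factor $K$ of a function of product form. Conversely, a function within a factor $K$ of product form is $K^4$-factorized.

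**Lemma 6.1.** *Let $U$ and $V$ be two disjoint families of spins whose joint density is $K$-factorized. Then for every $F\in L^2$,*
$$\operatorname{Var}(F)\le3K\big(\mathbb E[\operatorname{Var}(F\mid U)]+\mathbb E[\operatorname{Var}(F\mid V)]\big).$$

*Proof.* Integrating the hypothesis over $U'$ and $V'$ shows that the joint density is at least $K^{-1}$ times the product of its marginals. Put $F_U=\mathbb E[F\mid U]$ and $F_V=\mathbb E[F\mid V]$. Then
$$\operatorname{Var}(F_U)\le K\,\mathbb E[(F_U-F_V)^2]\le2K\big(\mathbb E[(F-F_U)^2]+\mathbb E[(F-F_V)^2]\big).$$
We conclude using $\operatorname{Var}(F)=\mathbb E[(F-F_U)^2]+\operatorname{Var}(F_U)$. ∎

### 6.2. Proof of Theorem 1.1.

**Rectangles.** Let $\gamma(R)$ be the supremum of $t_{\rm rel}$ over all boundary conditions and all couplings in $[0,\beta]$. If both sides of $R$ are less than $20$, then $\mu^\tau_R$ is within a constant factor of a product measure, so $\gamma(R)\le C$.

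Otherwise, up to symmetry, $R=[0,\ell]\times[0,h]$ with $h\le\ell\le L$ and $\ell\ge20$. Put $p=\lfloor\ell/4\rfloor$ and $p'=\lceil3\ell/4\rceil$. Let $U$ be the spins of $R^\circ$ with $x_1\le p$, and $V$ those with $x_1\ge p'$.

Up to factors depending only on $U$ or only on $V$, their joint density is the partition function of $[p,p']\times[0,h]$. This rectangle has width at least $\ell/2$. By Theorem 1.3, applied at its middle, the density is $K$-factorized.

Given $V$, the remaining spins form the model on $R_1=[0,p']\times[0,h]$ with some boundary condition. Given $U$, they form the model on $R_2=[p,\ell]\times[0,h]$. Each site belongs to at most two of these rectangles, so Lemma 6.1 gives
$$\gamma(R)\le6K\max\big(\gamma(R_1),\gamma(R_2)\big).$$
The area of each $R_i$ is at most $4/5$ of the area of $R$. The recursion thus ends after at most $C\log L$ steps, and
$$\gamma(R)\le C(6K)^{C\log L}\le\exp\big(C(\log L)^4\big).$$

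**The torus.** We may assume $L\ge20$. Let $U$ and $V$ be the spins in columns $0$ and $\lfloor L/2\rfloor$. Up to one-variable factors, their joint density is a product of two cylinder partition functions.

Cut each cylinder along row $0$. Its partition function becomes an integral, over the spins of that row, of the partition function of a rectangle of height $L$ times the edge weights of the row. By Theorem 1.3, the partition function of the rectangle is within a factor $K$ of a product of a left and a right function. Only one edge of the row joins the two halves, and its weight is within a constant factor of a constant. After integration, the cylinder partition function is within a factor $CK$ of product form. So Lemma 6.1 reduces the problem to the torus with one pinned column.

On that graph, take for $U$ and $V$ the rows $0$ and $\lfloor L/2\rfloor$. Their joint density is a product of two rectangle partition functions and one-variable factors. Theorem 1.3, rotated by a right angle, applies to both rectangles. A second use of Lemma 6.1 reduces the problem to the torus with one pinned row and one pinned column. This is an $L\times L$ square with a boundary condition, which was treated above.

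**Mixing time.** Let $\mathsf n\le L^2$ be the number of unpinned spins. With probability at least $7/8$, every spin is updated before time $t_0=\log(8\mathsf n)$. Condition on such a sequence of update times.

The last update of each spin has conditional density at most $C$ given the past. So the law at time $t_0$ has density at most $C^{\mathsf n}$ with respect to Lebesgue measure. The same bound, with a larger $C$, holds with respect to the equilibrium measure. By $L^2$ contraction, the total variation distance at time $t_0+t$ is at most
$$\tfrac18+C^{\mathsf n}e^{-t/t_{\rm rel}}.$$
Hence $t_{\rm mix}\le t_0+CL^2t_{\rm rel}$.

**Langevin dynamics.** The conditional density of a single spin lies between $c$ and $C$. The Poincaré inequality on the circle then gives $\mathbb E[\operatorname{Var}_xF]\le C\,\mathbb E[|\partial_{\theta_x}F|^2]$. Consequently
$$\operatorname{Var}(F)\le Ct_{\rm rel}\sum_x\mathbb E\big[|\partial_{\theta_x}F|^2\big],$$
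which is the claimed bound on the inverse spectral gap. ∎

### 6.3. Proof of Corollary 1.2.

Both Villain models are of the form $\mu^\tau_{\Lambda_{n+1}}$ for suitable couplings. In the free case, [GS20] fixes the spin at a root vertex. This does not affect the law of $\mathbf dm$, since a global rotation changes $m$ only by a gradient.

Part (1) follows from Theorem 1.1, because the distance to equilibrium decays geometrically after time $t_{\rm mix}$ and cannot increase when we pass from $\theta$ to $\mathbf dm$.

For part (2), let $F$ be a function of $q=\mathbf dm$ and put $\bar F=\mathbb E[F\mid\theta]$. For $x\in\Lambda_n$, let $\mathcal F_x$ be generated by $(\theta_y)_{y\ne x}$ and $(m(e))_{e\not\ni x}$. Put $\mathcal D_x=\mathbb E[\operatorname{Var}(F\mid\mathcal F_x)]$.

Given $\theta$, the variables $m(e)$ are independent. The Efron–Stein inequality therefore gives
$$\mathbb E[\operatorname{Var}(F\mid\theta)]\le4\sum_x\mathcal D_x.$$
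Next, the function $\mathbb E\big[\mathbb E[F\mid\mathcal F_x]\,\big|\,\theta\big]$ does not depend on $\theta_x$. By Jensen's inequality, $\mathbb E[\operatorname{Var}_x\bar F]\le\mathcal D_x$. Adding the two contributions to the variance,
$$\operatorname{Var}(F)=\mathbb E[\operatorname{Var}(F\mid\theta)]+\operatorname{Var}(\bar F)\le(4+t_{\rm rel})\sum_x\mathcal D_x.$$
Finally, the charges of the faces not containing $x$ are $\mathcal F_x$-measurable. Hence $\mathcal D_x\le\mathbb E\big[\operatorname{Var}(F\mid(q_f)_{f\not\ni x})\big]$. The sum of these terms over $x$ is the Dirichlet form of the chain in (2). ∎

## References

[Aiz97] M. Aizenman. On the number of incipient spanning clusters. *Nuclear Phys. B* 485 (1997).

[AHPS21] M. Aizenman, M. Harel, R. Peled, J. Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498.

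[BB19] R. Bauerschmidt, T. Bodineau. A very simple proof of the LSI for high temperature spin systems. *J. Funct. Anal.* 276 (2019).

[BM20] S. Becker, A. Menegaki. Spectral gap in mean-field $O(n)$ models. *Comm. Math. Phys.* 380 (2020).

[BPR24] R. Bauerschmidt, J. Park, P.-F. Rodriguez. The discrete Gaussian model, I and II. *Ann. Probab.* 52 (2024).

[Cha98] L. Chayes. Discontinuity of the spin-wave stiffness for the two-dimensional XY model. *Comm. Math. Phys.* 197 (1998).

[COS24] P. Caputo, S. Ott, A. Shapira. Relaxation time and topology in 1D $O(N)$ models. arXiv:2407.12610.

[CS21] C. Cosco, A. Shapira. Topologically induced metastability in periodic XY chain. arXiv:2001.07950.

[DF22] J. Dubédat, H. Falconet. Random clusters in the Villain and XY models. arXiv:2210.03620.

[DL26] L. D'Alimonte, P. Lammers. Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. arXiv:2603.28734.

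[FS81] J. Fröhlich, T. Spencer. The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. *Comm. Math. Phys.* 81 (1981).

[GG26] S. Ganguly, R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

[GL18] R. Gheissari, E. Lubetzky. Mixing times of critical two-dimensional Potts models. *Comm. Pure Appl. Math.* 71 (2018).

[Gri06] G. Grimmett. *The Random-Cluster Model.* Springer, 2006.

[GS20] C. Garban, A. Sepúlveda. Quantitative bounds on vortex fluctuations in $2d$ Coulomb gas and maximum of the integer-valued Gaussian free field. arXiv:2012.01400.

[KR80] S. Karlin, Y. Rinott. Classes of orderings of measures and related correlation inequalities, I. *J. Multivariate Anal.* 10 (1980).

[LMST13] E. Lubetzky, F. Martinelli, A. Sly, F. L. Toninelli. Quasi-polynomial mixing of the 2D stochastic Ising model with "plus" boundary up to criticality. *J. Eur. Math. Soc.* 15 (2013).

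[LS12] E. Lubetzky, A. Sly. Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.* 313 (2012).

[Mar99] F. Martinelli. Lectures on Glauber dynamics for discrete spin models. *Lecture Notes in Math.* 1717, Springer, 1999.

[Mia26] T. Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786.

[NW19] C. M. Newman, W. Wu. Lee–Yang property and Gaussian multiplicative chaos. *Comm. Math. Phys.* 369 (2019).

[OAI26] OpenAI. BKT universality for height and planar spin fields. Preprint, github.com/openai/math, 2026.

[PW26] J. Park, W. Wu. Two dimensional Villain model in the BKT phase. arXiv:2610.10083.

[Shl80] S. B. Shlosman. Phase transitions for two-dimensional models with isotropic short-range interactions and continuous symmetries. *Comm. Math. Phys.* 71 (1980).

[Wol89] U. Wolff. Collective Monte Carlo updating for spin systems. *Phys. Rev. Lett.* 62 (1989).
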